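\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bangle}[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Index and total curvature of minimal hypersurfaces]{Index and total curvature of immersed minimal hypersurfaces up to dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Morse index of a complete two-sided minimal immersion $\Sigma^n\to\RR^{n+1}$, $3\le n\le 6$, is comparable to its total curvature $\int|A|^n$, with constants depending only on $n$. More generally, we obtain two-sided bounds of Weyl type for the number of eigenvalues of the Jacobi operator below any negative level. No embeddedness or volume growth is assumed, and the restriction $n\le 6$ is necessary. As a consequence, the number of ends and all the Betti numbers are bounded linearly by the index.
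\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma^n\to\RR^{n+1}$ be a complete two-sided minimal immersion with second fundamental form $A$. The second variation of area is
\[Q(f,f)=\int_\Sigma|\nabla f|^2-|A|^2f^2 .\]
For $E\ge0$, let $\ind_E(\Sigma)$ be the supremum of the dimensions of subspaces of $C_c^\infty(\Sigma)$ on which $Q(f,f)+E\int f^2$ is negative definite. Thus $\ind_E$ counts the eigenvalues below $-E$, and $\ind=\ind_0$ is the Morse index. In a Riemannian manifold we use the same notation, with the usual Ricci term in $Q$.

In $\RR^3$, finite index is equivalent to finite total curvature \cite{FC}, and the two quantities bound each other linearly (see \cite{Ros,CM}). This rests on the Gauss--Bonnet formula, which converts bounds on topology into bounds on curvature. For $n\ge3$, the Cwikel--Lieb--Rozenblum inequality gives $\ind(\Sigma)\le C\int|A|^n$ \cite{BB,Tysk}. In the other direction, C. Li \cite{Li} used harmonic $1$-forms, following Ros \cite{Ros} and Savo \cite{Savo}, to prove that if the total curvature is finite then
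\[\ind(\Sigma)+\operatorname{nullity}(\Sigma)\ge\frac{2}{n(n+1)}\left(\#\textrm{ends}+b_1(\bar\Sigma)-1\right),\]
where $\bar\Sigma$ is the compactification of $\Sigma$. He asked how the index depends on the topology in general. His method was sharpened by Chodosh--Gianocca \cite{CG}, who characterized the catenoid by its index, and by J. Li \cite{JLi}. It does not control the middle Betti numbers or the curvature.

Blow-up and covering arguments do reach these quantities, but they have required a volume bound. See Chodosh--Ketover--M\'aximo \cite{CKM} and Song \cite{Song}; the latter bounds the total Betti number of a closed embedded minimal hypersurface by $C(1+\ind)$, with $C$ depending on the volume. Without a volume bound, even the case of index zero is the stable Bernstein problem. It was solved for $n=3,4,5,6$ in \cite{CL}, \cite{CLMS}, \cite{Maz} and \cite{HLW} respectively.

In this paper we show that the Cwikel--Lieb--Rozenblum inequality can be reversed, at every energy level and in all of these dimensions.

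\begin{theo}\label{main}
Let $3\le n\le6$. There is $C=C(n)$ such that every complete connected two-sided minimal immersion $\Sigma^n\to\RR^{n+1}$ satisfies
\[C^{-1}\int_{\{|A|^2>CE\}}|A|^n\le\ind_E(\Sigma)\le C\int_{\{|A|^2>E\}}|A|^n\qquad\textrm{for all }E\ge0.\]
In particular,
\[C^{-1}\int_\Sigma|A|^n\le\ind(\Sigma)\le C\int_\Sigma|A|^n .\]
\end{theo}

The new statement is the lower bound. It fails for every $n\ge7$, since there are then smooth complete area-minimizing hypersurfaces that are not flat \cite{HS}. Integrating in $E$ shows that all higher norms of the curvature are also determined by the spectrum, up to constants.

\begin{coro}\label{LT}
Let $\lambda_1\le\lambda_2\le\dots$ be the negative min-max values of $Q$. For $\Sigma$ as above and $p>n$, there is $C=C(n,p)$ with
\[C^{-1}\int_\Sigma|A|^p\le\sum_i|\lambda_i|^{(p-n)/2}\le C\int_\Sigma|A|^p .\]
\end{coro}

The first application answers Li's question for $n\le6$, up to the value of the constant.

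\begin{theo}\label{topology}
Let $\Sigma$ be as in Theorem \ref{main}, not flat, and of finite index. Then $\Sigma$ is homotopy equivalent to a complex with at most $C(n)\ind(\Sigma)$ cells, and for every field $\mathbb F$,
\[\#\mathrm{ends}+\sum_{i=0}^nb_i(\Sigma;\mathbb F)\le C(n)\ind(\Sigma).\]
\end{theo}

The second application concerns closed manifolds. For surfaces, the additive bound below was conjectured by Song \cite{Song} and proved by Caniato \cite{Can}, who asked whether it holds for $3\le n\le6$.

\begin{theo}\label{closed}
Let $M^{n+1}$ be a closed Riemannian manifold, $3\le n\le6$. Every closed two-sided minimal immersion $\Sigma^n\to M$ satisfies
\[\int_\Sigma|A|^n\le C(n)\ind(\Sigma)+C(M)\vol(\Sigma).\]
Moreover $\sum_ib_i(\Sigma;\mathbb F)\le C(M)(\ind(\Sigma)+\vol(\Sigma))$ for every field $\mathbb F$. This last inequality also holds for one-sided embedded $\Sigma$.
\end{theo}

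The proofs rely on a Bernstein theorem for incomplete hypersurfaces. In its statement, $r$ should be thought of as the distance to a singular set. The hypothesis says that this set has codimension $n$ as seen by the Green's function.

\begin{theo}\label{rigidity}
Let $\Sigma^n\to\RR^{n+1}$, $3\le n\le6$, be a connected two-sided stable minimal immersion without boundary, with induced metric $g$. Suppose $r:\Sigma\to(0,1]$ is locally Lipschitz, $|\nabla r|\le1$, $r|A|$ is bounded, and $r^{-2}g$ is complete. Let $G$ be the minimal Green's function with pole $y\in\Sigma$, and let $\rho$ be the Euclidean distance to $y$. If
\begin{equation}\label{H}
\sum_{j\ge2}j^{-5/2}\,2^{jn}\int_{\{r<2^{-j}\}}Ge^{-\rho}<\infty,
\end{equation}
then $A\equiv0$.
\end{theo}

Let us describe the argument. As in \cite{Song}, we select disjoint unstable balls, whose number is at most the index. Let $r$ be, roughly, the distance to them. An integral Laplacian comparison in the spirit of \cite{PW} bounds the total curvature by the index plus the number $N$ of places where $r|A|$ is not small. If $N$ is much larger than the index, we blow up at a typical such place, as in \cite{BS}. The limit is stable and not flat. It is incomplete, and we have no bound on its volume. However, the Green's kernel is symmetric, so averaging over the pole gives \eqref{H}. This contradicts Theorem \ref{rigidity}.

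For $r\equiv1$, Theorem \ref{rigidity} is the known stable Bernstein theorem. Our proof of it follows the scheme of Hong--Li--Wang \cite{HLW}: combine divergence identities for a Green's function and the curvature, prove that the subcritical moments are finite, and deduce flatness. Related Green's function arguments appear in \cite{Col,CL,Wang}, and Green's kernels of Schr\"odinger operators were used for $n=3$ in \cite{CCMMR}. Since those results do not apply to our incomplete limits, we give a full proof.

Our constants come from a compactness argument and are not explicit. For the ends and $b_1$ alone, the estimates of \cite{Li,CG,JLi} are effective. It would be interesting to know whether the catenoid maximizes the ratio of total curvature to index.

\section{The distance to the unstable balls}\label{scale}

Fix $d=d(n)$ so large that every closed Riemannian $(n+1)$-manifold embeds isometrically in $\RR^d$. Call a complete submanifold $M^{n+1}\subset\RR^d$ \emph{$\kappa$-flat} if its second fundamental form satisfies $|\nabla^i\mathrm{II}|\le\kappa^{i+1}$ for $i=0,1,2$.

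In Sections \ref{scale}--\ref{mainproof}, $3\le n\le 6$, $\kappa>0$ is small depending on $n$, and $\Sigma$ is a complete connected two-sided minimal immersion into a $\kappa$-flat $M$. We assume that
\[I=\ind_{\kappa^2}(\Sigma)<\infty.\]
Balls $B_t(x)$ are intrinsic, $|x-y|$ is the distance in $\RR^d$, and constants depend only on $n$ unless indicated.

Call an open set \emph{almost stable} if $Q(f,f)\ge-\kappa^2\int f^2$ for all $f$ compactly supported in it. Among any disjoint open sets, at most $I$ fail to be almost stable. The function
\[\sigma(x)=\sup\{t\le1:B_t(x)\textrm{ is almost stable}\}\]
is positive and $1$-Lipschitz, and $\{\sigma<1\}$ is bounded. The standard point-picking argument and Theorem \ref{rigidity} with $r\equiv1$ give $|A|\le C/\sigma$. We assume that $\sigma\not\equiv1$, since otherwise there will be nothing to prove.

Choose $x_1,x_2,\dots$ inductively, and write $\sigma_i=\sigma(x_i)$. The point $x_k$ minimizes $\sigma$ among the points $x$ with $d(x,x_i)\ge2\sigma(x)+2\sigma_i$ for all $i<k$. We stop when no such point has $\sigma<1$. The balls $B_{2\sigma_i}(x_i)$ are disjoint and not almost stable, so at most $I$ points are chosen. Put
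\[r=\min_i\big(\sigma_i+d(\cdot,x_i)\big),\qquad\bar r=\min(r,1),\qquad\tilde g=\bar r^{-2}g.\]
If $\sigma(x)<1$, then $d(x,x_i)<2\sigma(x)+2\sigma_i$ for some $i$ with $\sigma_i\le\sigma(x)$. Hence $r(x)\le5\sigma(x)$, and so
\begin{equation}\label{curv}
|A|\le C/\bar r\quad\textrm{on }\Sigma.
\end{equation}
Therefore each ball $B_{c\bar r(x)}(x)$ is a graph with uniform estimates. In particular, a $\tilde g$-ball of radius $L$ has $\tilde g$-volume at most $C(L)$, and contains at most $C(L)$ points of any $1$-separated set.

We will work with the scale-invariant quantities
\[d\mu=r^{-n}d\!\vol,\qquad\fh=\Div(r^{1-n}\nabla r),\qquad a=r\,(|A|^2+\kappa^2)^{1/2}.\]
We have $a\le C$ on $\{r\le8\}$. Since $r$ is locally semiconcave away from the $x_i$, the distribution $\fh=\fh_+-\fh_-$ is a measure with nonpositive singular part. Its regular part is $h\,d\mu$, where $h=r\Delta r-(n-1)$. For a Lipschitz function $m=m(r)$,
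\begin{equation}\label{prod}
\Div(m\,r^{1-n}\nabla r)=rm'\,d\mu+m\,\fh .
\end{equation}
The quantity we want to bound is
\[P=I+\int_{\{r\le1\}}a^{3/4}\,d\mu ,\]
which is finite because $r$ is proper.

\begin{lemm}\label{comparison}
For every $0<R\le8$,
\[\mu(R/2\le r\le R)+|\fh|(r\le4)+\int_{\{r\le8\}}a^{3/4}d\mu\le CP.\]
Moreover $\fh_+(U)\le CI+C\mu(U)$ for every Borel set $U\subset\{r\le8\}$.
\end{lemm}

\begin{proof}
Up to a null set, $\Sigma$ is the disjoint union of minimizing geodesic segments issuing from the $x_i$, along which $r=\sigma_i+t$ for the arclength $t$. Put $\tau=\log r$ and write $d\mu=J\,d\tau\,d\theta$ in polar coordinates about $x_i$. The Gauss equation gives $\Ric\ge-Ca^2r^{-2}$, so the Riccati inequality yields
\[\partial_\tau\log J=h,\qquad\partial_\tau h\le-h+Ca^2 .\]
For $t\le\sigma_i$, the comparison theorem gives $h\le C\sigma_i/t$ and $J\le C(t/\sigma_i)^{n-1}$. These initial segments therefore contribute at most $CI$ to $\fh_+$. Beyond them, $h\le C$ as long as $r\le8$. This proves the last assertion. Beyond the initial segments we also have
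\[\partial_\tau\big((e^h-1)_+J\big)\le(-h_++Ca^2)J .\]
Integrating, we get for $R\le8$
\[\fh_+(r\le R)\le CI+C\int_{\{r\le R\}}a^2d\mu .\]
Next integrate \eqref{prod}, with $m=1$ for $r\le R/2$, $m=0$ for $r\ge R$, and $m$ linear in $\log r$ in between. This gives
\[\fh_-(r\le R/2)+\mu(R/2\le r\le R)\le\fh_+(r\le R).\]
Taking $R=1$, we obtain $\mu(1/2\le r\le1)\le CP$.

Finally, $\mu(1\le r\le8)\le C\mu(1/2\le r\le1)+CI$. Indeed, if $\sigma_i\le1/4$ then $h\le C$ on $\{1/2\le r\le 8\}$ along the segments from $x_i$, while if $\sigma_i>1/4$ then $J\le C$ on $\{r\le8\}$. Thus $\int_{\{r\le8\}}a^{3/4}d\mu\le CP$, and the previous two displays give the remaining bounds.
\end{proof}

\begin{prop}\label{reduction}
There is $\epsilon=\epsilon(n)>0$ with the following property. Let $\cY$ be a maximal subset of $\{r\le2,\ a>\epsilon\}$ that is $1$-separated for $\tilde g$, and let $N=\#\cY$. Then $P\le C(I+N)$.
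\end{prop}

\begin{proof}
Let $q=a/r$. The Simons and Kato inequalities in a Riemannian manifold \cite[Section 1]{SSY} give
\[\tfrac12\Delta|A|^2\ge|\nabla A|^2-Cq^4,\qquad|\nabla A|^2\ge\tfrac54|\nabla|A||^2-C\kappa^4,\]
where we used $\frac2n>\frac14$. Hence $q\Delta q\ge\frac14|\nabla q|^2-Cq^4$, and $-\Delta q^{3/4}\le Cq^{11/4}$.

Multiply this by a nonincreasing smooth function $\phi(r)$ which equals $r^{-(n-2-3/4)}$ for $r\le1$ and vanishes for $r\ge2$. The measure $-\Delta\phi$ is given by \eqref{prod} with $m=-r^{n-1}\phi'\ge0$. For $r\le1$, $m$ is a positive multiple of $r^{3/4}$. We obtain
\[\int_{\{r\le1\}}a^{3/4}d\mu\le C\int_{\{r\le2\}}a^{3/4}\big(d\fh_-+a^2d\mu+1_{\{r\ge1\}}d\mu\big).\]
By Lemma \ref{comparison}, the set $\{a\le\epsilon\}$ contributes at most $C\epsilon^{3/4}P$ to the right side. Fix $\epsilon$ so that this is at most $P/2$.

To treat the rest, take $0\le\chi\le1$ with $|\nabla\chi|\le1/\bar r$, equal to $1$ within $\tilde g$-distance $1$ of $\cY$ and to $0$ beyond distance $2$. Its support lies in $\{r\le4\}$ and has $\mu$-measure at most $CN$. By Lemma \ref{comparison},
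\[\int\chi\,d\fh_-=\int\chi\,d\fh_++\int r^{1-n}\bangle{\nabla r,\nabla\chi}\le C(I+N).\]
So the set $\{a>\epsilon\}$ contributes at most $C(I+N)$.
\end{proof}

\section{Green's functions with poles in $\cY$}

Let $\Gamma(x,y)=\Gamma(y,x)$ be the minimal positive kernel of $(\kappa-\Delta)^{-1}$ on $\Sigma$, and put $\zeta_R(x,y)=\exp(-\sqrt{1+|x-y|^2/R^2})$.

\begin{lemm}\label{mass}
For all $x\in\Sigma$ and $R>0$, $\int_\Sigma\Gamma(x,\cdot)\,\zeta_R(x,\cdot)\le CR^2$.
\end{lemm}

\begin{proof}
Let $\rho=|x-\cdot|$. Then $|\nabla\rho|\le1$ and $\Delta\rho^2\ge2n-C\kappa\rho$. For small $\kappa$,
\[(\kappa-\Delta)(R^2+\rho^2)^{-1/4}\ge\frac{\frac n2-\frac54-C\kappa\rho+\kappa\rho^2}{(R^2+\rho^2)^{5/4}}\ge\frac18(R^2+\rho^2)^{-5/4}.\]
Since $\Gamma$ is minimal, $\int\Gamma(x,\cdot)(R^2+\rho^2)^{-5/4}\le8R^{-1/2}$.
\end{proof}

For $y\in\cY$ and $j\ge2$, set $R_y=\bar r(y)$ and
\[W_y=R_y^{n-2}\,\Gamma(\cdot,y)\,\zeta_{R_y}(\cdot,y),\qquad\cM_y(j)=(2^{-j}R_y)^{-n}\int_{\{r<2^{-j}R_y\}}W_y .\]

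\begin{lemm}\label{barrier}
We have
\[\cM_y(j)\le C+C\int_{\{r\le R_y/2\}}W_y\,\min(2^jr/R_y,1)^n\,d\fh_- .\]
\end{lemm}

\begin{proof}
Rescale so that $R_y=1$. The kernel is then that of $(\kappa'-\Delta)^{-1}$ for some $\kappa'>0$. The function $\zeta=\zeta_1(\cdot,y)$ satisfies $|\nabla\zeta|+|\Delta\zeta|\le K\zeta$ with $K=K(n)$. Let $\delta=2^{-j}$, and let $\chi\ge0$ be a fixed cutoff equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Define
\[m(t)=\min(t/\delta,1)^ne^{(2K+1)t}\chi(t),\qquad\phi(r)=\int_r^\infty t^{1-n}m(t)\,dt .\]
By \eqref{prod},
\[-\Delta(\phi\zeta)\ge\zeta\big((m'-2Km)r^{1-n}-K\phi-m\,\fh_-\big).\]
On $\{r\le1/4\}$ we have $(m'-2Km)r^{1-n}\ge n\delta^{-n}1_{\{r<\delta\}}+mr^{1-n}$, and
\[K\phi\le C\max(r,\delta)^{2-n}\le\max(r,\delta)^{1-n}+C .\]
On $\{r\ge1/4\}$ these terms are bounded. Therefore
\[(\kappa'-\Delta)(\phi\zeta)\ge\zeta\big(\delta^{-n}1_{\{r<\delta\}}-C-m\,\fh_-\big).\]
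The function $\phi\zeta$ has compact support and vanishes near $y$. Hence the left side integrates to zero against $\Gamma(\cdot,y)$. Now apply Lemma \ref{mass}.
\end{proof}

\begin{prop}\label{transport}
For every $j\ge2$, $\sum_{y\in\cY}\cM_y(j)\le CN+CjP$.
\end{prop}

\begin{proof}
Fix $x\in\Sigma$ and an integer $l\ge0$. Consider the points $y\in\cY$ with $2^{-l-1}<R_y\le2^{-l}$ and $r(x)\le R_y/2$. For these, $d(x,y)\ge R_y/2$, so the Harnack inequality for $\Gamma(x,\cdot)$ gives
\[W_y(x)\le C4^{l}\int_{B_{R_y/4}(y)}\Gamma(x,\cdot)\,\zeta_{2^{-l}}(x,\cdot).\]
The balls $B_{R_y/4}(y)$ are disjoint. By Lemma \ref{mass}, the sum of $W_y(x)$ over these $y$ is at most $C$. Summing over the $l$ with $2^{-l}\ge2r(x)$, we find
\[\sum_{y:\,R_y\ge2r(x)}W_y(x)\min(2^jr(x)/R_y,1)^n\le Cj .\]
Integrate against $\fh_-$ over $\{r\le1/2\}$ and use Lemmas \ref{barrier} and \ref{comparison}.
\end{proof}

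\section{Proof of the main theorem}\label{mainproof}

\begin{theo}\label{general}
There are $\kappa_0>0$ and $C$, depending only on $n$, such that if $\kappa\le\kappa_0$ then
\[\int_{\{|A|>C\}}|A|^n\le CI,\qquad\textrm{and}\qquad\vol B_1(x)\le CI\quad\textrm{whenever }|A|(x)>C.\]
\end{theo}

\begin{proof}
It suffices to prove $N\le CI$. Indeed, Proposition \ref{reduction} then gives $P\le CI$. By \eqref{curv}, $\{|A|>C\}\subset\{r\le1\}$ for a suitable $C$, and $\int_{\{r\le1\}}|A|^n\le CP$. Summing Lemma \ref{comparison} over dyadic $R$ gives $\vol(r\le2)\le CP$, which implies the second claim.

Suppose there is a sequence $\Sigma_i$ with $\kappa_i\to0$ and $N_i/I_i\to\infty$. Then $P_i\le CN_i$. By Proposition \ref{transport}, at least half of the points $y\in\cY_i$ satisfy
\begin{equation}\label{goodpoint}
\sum_{j\ge2}j^{-5/2}\cM_y(j)\le C .
\end{equation}
Consider also the $\tilde g$-balls of radius $L$ centered in $\cY_i$ that are not almost stable. A maximal disjoint subfamily has at most $I_i$ members, so there are at most $C(L)I_i$ such balls. We can therefore choose $L_i\to\infty$ and $y_i\in\cY_i$ so that \eqref{goodpoint} holds at $y_i$ and the $\tilde g$-ball of radius $L_i$ about $y_i$ is almost stable.

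Translate $y_i$ to the origin, dilate by $R_{y_i}^{-1}\ge1$, and put $r_i=\min(r/R_{y_i},1)$. Then $r_i(y_i)=1$, $|\nabla r_i|\le1$ and $r_i|A|\le C$. The local graphical estimates give a subsequence of pointed immersions converging locally in $C^{2,\alpha}$ to a connected two-sided minimal immersion $(\Sigma_\infty,y)\to\RR^{n+1}$. The functions $r_i$ converge to a function $r_\infty$ for which $r_\infty^{-2}g$ is complete. Each compact subset of $\Sigma_\infty$ is approximated inside the almost stable balls, so $\Sigma_\infty$ is stable. Since $a(y_i)>\epsilon$ and $\kappa_i\to0$, we have $|A|(y)>0$.

The rescaled kernels $R_{y_i}^{n-2}\Gamma(\cdot,y_i)$ dominate the Dirichlet kernels of compact domains. Hence their lower limit is at least the minimal Green's function of $\Sigma_\infty$. By Fatou's lemma, \eqref{goodpoint} implies \eqref{H} on $\Sigma_\infty$. This contradicts Theorem \ref{rigidity}.
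\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{LT}]
For $E>0$, dilate $\Sigma$ so that $E$ becomes $\kappa_0^2$. The lower bound follows from Theorem \ref{general}, or is trivial if $\ind_E=\infty$. Since $\ind_E\le\ind$, letting $E\to0$ gives the case $E=0$.

The Michael--Simon inequality \cite{MS} gives $\|f\|_{2n/(n-2)}\le C\|\nabla f\|_2$. By \cite{LS}, this implies that $-\Delta-V$ has index at most $C\int V_+^{n/2}$. Taking $V=|A|^2-E$ gives the upper bound.

The corollary follows from $\sum|\lambda_i|^\beta=\beta\int_0^\infty E^{\beta-1}\ind_E(\Sigma)\,dE$ with $\beta=(p-n)/2$.
\end{proof}

\section{Rigidity of stable hypersurfaces}

In this section we prove Theorem \ref{rigidity}, independently of the results above. Constants may now depend on $\Sigma$. Normalize $G$ so that $G\sim\rho^{2-n}$ at $y$. Since $\rho^{2-n}$ is superharmonic, $G$ exists. Comparison with this function, and the computation in Lemma \ref{mass} with $\kappa=0$, give
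\begin{equation}\label{Gbounds}
G\le\rho^{2-n},\qquad\int_{\{\rho\le R\}}G\le CR^2 .
\end{equation}
Write $(\mathrm H_p)$ for condition \eqref{H} with $2^{jp}$ in place of $2^{jn}$. It weakens as $p$ decreases. Call a weight $v>0$ \emph{$p$-parabolic} if there are compactly supported Lipschitz functions $0\le\chi_i\le1$, eventually equal to $1$ on each compact set, with $\int|\nabla\chi_i|^pv\to0$.

\begin{lemm}\label{cutoff}
Assume $(\mathrm H_p)$ with $p\ge3$. Then $G$ is $p$-parabolic, and for $\epsilon>0$,
\begin{equation}\label{rep}
-\int G\,\Delta(1+\rho^2)^{-\epsilon/2}=(n-2)|S^{n-1}| .
\end{equation}
\end{lemm}

\begin{proof}
Let $\xi$ be a cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\tilde d$ be the distance from $y$ in $r^{-2}g$. The function $\chi=\xi(\rho/R)\,\xi(-J^{-1}\log_2r)\,\xi(\tilde d/L)$ has compact support. By \eqref{Gbounds} and $(\mathrm H_p)$,
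\[\int|\nabla\chi|^pG\le CR^{2-p}+C(R)J^{5/2-p}+C(R,J)L^{-p}.\]
Choose $R$, then $J$, then $L$ large.

For \eqref{rep}, apply Green's identity to $(1+\rho^2)^{-\epsilon/2}\xi(\rho/R)\xi(\tilde d/L)$. Away from $y$, the Cheng--Yau estimate gives $|\nabla G|\le CG/r$. So the terms involving the last cutoff are at most $C(R)L^{-1}\int_{\{\rho\le2R\}}Gr^{-2}$. This integral is finite by $(\mathrm H_p)$. Let $L\to\infty$. The terms involving $\xi(\rho/R)$ are $O(R^{-\epsilon})$ by \eqref{Gbounds}.
\end{proof}

Below, $u$ is a positive smooth function on $\Sigma\setminus\{y\}$ tending to infinity at $y$, and
\[X=\nabla\log u,\qquad w=|X|.\]
A \emph{test function} is a nonnegative Lipschitz function with compact support in $\Sigma\setminus\{y\}$.

\begin{lemm}\label{descent}
Suppose that $u^{s_2}$ is $p$-parabolic, and that
\[\int\chi^pw^pu^s\le C_0\int|\nabla\chi|^pu^s\]
for all $s\in[s_1,s_2]$ and all test functions $\chi$. Then $u^s$ is $p$-parabolic for all $s\in[s_1,s_2]$.
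\end{lemm}

\begin{proof}
Suppose $u^s$ is $p$-parabolic, with cutoffs $\chi_i$. Let $\chi_0$ vanish near $y$ and equal $1$ outside a compact neighborhood $U$ of $y$. Apply the hypothesis to $\chi_0\chi_i\max(u,\delta)^{-\epsilon}$, where $\epsilon\le\epsilon_0(C_0,p)\le1$. The term in which the last factor is differentiated can be absorbed. Letting $i\to\infty$ and then $\delta\to0$ gives $\int_{\Sigma\setminus U}w^pu^{s'}<\infty$, where $s'=s-p\epsilon$.

The cutoffs $\chi=\chi_i\min(1,u/\delta)$ satisfy
\[\int|\nabla\chi|^pu^{s'}\le C\delta^{s'-s}\int|\nabla\chi_i|^pu^s+C\int_{\{u<\delta\}}w^pu^{s'}.\]
Choosing $\delta$ small and then $i$ large, we see that $u^{s'}$ is $p$-parabolic. Finitely many such steps cover $[s_1,s_2]$.
\end{proof}

\subsection*{The case $n=3$}
Take $u=G$, so that $\Div X=-w^2$. Integration by parts gives $\int w^2F^2\le4\int|\nabla F|^2$ for test functions $F$. Suppose that $v>0$ satisfies
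\[v\Delta v\ge k|\nabla v|^2-\delta|A|^2v^2,\]
with $k,\delta\ge0$. Let $\psi$ be a test function, and put $F=\psi vG^\tau$ and $\beta=\tau^2+k\tau(1-\tau)$. Multiplying by $\psi^2G^{2\tau}$ and integrating by parts, we get
\[(1+k)\int|\nabla F|^2\le\int(\delta|A|^2+\beta w^2)F^2+C\int vG^\tau|\nabla\psi|\big(|\nabla F|+wF+vG^\tau|\nabla\psi|\big).\]
If $\beta\ge0$ and $\delta+4\beta<1+k$, stability then gives
\begin{equation}\label{three}
\int(|A|^2+w^2)\psi^2v^2G^{2\tau}\le C\int|\nabla\psi|^2v^2G^{2\tau}.
\end{equation}

By the Bochner formula, the refined Kato inequality and $\Ric\ge-\frac23|A|^2$, we may take $v=(|\nabla G|^2+\epsilon)^{1/4}$ with $k=0$ and $\delta=\frac13$. For $s\in[\frac12,1]$ and $\tau=(s-1)/2$ we have $\delta+4\beta\le\frac7{12}$. Let $\epsilon\to0$, put $\psi=\chi^{3/2}$, and apply H\"older's inequality. This gives the hypothesis of Lemma \ref{descent} with $p=3$. Together with Lemma \ref{cutoff}, it shows that $G^{1/2}$ is $3$-parabolic.

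By the Simons identity and $|\nabla A|^2\ge\frac53|\nabla|A||^2$, we may also take $v=(|A|^2+\epsilon)^{1/4}$ with $k=\frac13$ and $\delta=\frac12$. For $\tau=\frac14$ we have $\delta+4\beta=1<\frac43$. Thus \eqref{three} gives
\[\int\psi^2|A|^3G^{1/2}\le C\int|\nabla\psi|^2|A|G^{1/2}.\]
Cutting off at distance $t$ from $y$ costs $O(t^{1/2})$, so $\psi$ need not vanish near $y$. With $\psi=\chi_i^{3/2}$ we obtain $\int\chi_i^3|A|^3G^{1/2}\le C\int|\nabla\chi_i|^3G^{1/2}\to0$. Hence $A\equiv0$.

\subsection*{The cases $n=4,5,6$}
For $n=5$ we will use only $(\mathrm H_4)$. The case $n=4$ then follows by passing to $\Sigma\times\RR$, with the same $r$. Indeed, the integral of the Green's function of the product over the $\RR$ factor is a constant multiple of $G$, so the product satisfies $(\mathrm H_4)$. Let $s_0=\frac{n-4}{n-2}$, and set
\[(\gamma,s_2)=(0,1)\quad\textrm{if }n=5,\qquad(\gamma,s_2)=(\tfrac25,\tfrac75)\quad\textrm{if }n=6.\]
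Let $u$ be the minimal Green's function of $\Delta+\gamma|A|^2$, normalized by $u\sim\rho^{2-n}$ at $y$. Then $u\ge G$.

\begin{lemm}\label{start}
The function $u$ exists, and $u^{s_2}$ is $4$-parabolic.
\end{lemm}

\begin{proof}
For $n=5$ this is Lemma \ref{cutoff}. Let $n=6$ and $0\le\gamma'<1$. Stability and the Michael--Simon inequality give $\int|\nabla f|^2-\gamma'|A|^2f^2\ge c\|f\|_3^2$. Take the Dirichlet Green's functions of $\Delta+\gamma'|A|^2$ on an exhaustion, and subtract from them a fixed cutoff of the first one. The differences solve an equation with a fixed smooth compactly supported right side, so they are bounded in $L^3$. Thus the minimal Green's function exists, and it lies in $L^3$ outside any neighborhood $U$ of $y$.

Let $u_*$ be this function for $\gamma'=\frac{14}{15}$. Then $G^{4/7}u_*^{3/7}$ is a supersolution for $\Delta+\frac25|A|^2$ with the same pole as $u$, so it dominates $u$. If $\chi=1$ on $U$, H\"older's inequality gives
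\[\int|\nabla\chi|^4u^{7/5}\le\Big(\int|\nabla\chi|^5G\Big)^{4/5}\Big(\int_{\Sigma\setminus U}u_*^3\Big)^{1/5}.\]
Now apply Lemma \ref{cutoff} with $p=5$.
\end{proof}

Put $B=\nabla^2u/u$ and
\begin{gather*}
\Div_sY=u^{-s}\Div(u^sY),\qquad S(f)=|A|^2f^2-\big|\nabla f+\tfrac s2fX\big|^2,\\
\cE=|A|^4+w^4+|\nabla A|^2+|B|^2 .
\end{gather*}
The following pointwise statement is proved in the appendix.

\begin{prop}\label{algebra}
For each $s\in[s_0,s_2]$ there are a smooth vector field $Y$ on $\Sigma\setminus\{y\}$ with $|Y|\le C\cE^{3/4}$, and constants $0\le c_1,c_2\le C$, such that
\[\cL=\Div_sY+c_1S(|A|)+c_2S(w)\]
has the following properties almost everywhere.
\begin{enumerate}
\item If $s>s_0$, then $\cL\ge c\,\cE$, where $c>0$ is uniform on compact subsets of $(s_0,s_2]$.
\item If $s=s_0$, then $c_2=0$, and there is a function $\cE'$ with
\begin{gather*}
|A|^4+|A|^2w^2+|\nabla A|^2\le\cE'\le C\cE,\qquad\cL\ge c\,\cE',\\
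\big|\bangle{Y,X}-\tfrac12w^4\big|\le C\big(\cE'+w^2\sqrt{\cE'}\big).
\end{gather*}
\end{enumerate}
\end{prop}

Let $\psi$ be a test function, and write $f_1=|A|$, $f_2=w$. Stability applied to $\psi f_iu^{s/2}$ gives
\begin{equation}\label{integrated}
\int\psi^2u^s\cL\le\int u^s\Big(-\bangle{Y,\nabla\psi^2}+\sum_ic_i\big(\bangle{\nabla\psi^2,f_i\nabla f_i+\tfrac s2f_i^2X}+f_i^2|\nabla\psi|^2\big)\Big).
\end{equation}
For $s>s_0$, take $\psi=\chi^2$. Young's inequality gives
\[\int\chi^4\cE u^s\le C\int|\nabla\chi|^4u^s,\]
locally uniformly in $s$. Fix $T\ge1$ so large that the component $U$ of $\{u>T\}$ around $y$ is a small punctured ball. By Lemmas \ref{start} and \ref{descent},
\begin{equation}\label{subcritical}
u^s\textrm{ is $4$-parabolic and }\int_{\Sigma\setminus U}\cE u^s<\infty\quad\textrm{for every }s\in(s_0,s_2].
\end{equation}

It remains to treat the critical exponent. For small $\eta>0$, let $\psi^2=(T/u)^\eta$ on $U$ and $\psi^2=(u/T)^\eta$ on $\Sigma\setminus U$. Define
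\[\Theta_{\rm in}=\eta\int_U\psi^2u^{s_0}w^4,\qquad\Theta_{\rm out}=\eta\int_{\Sigma\setminus U}\psi^2u^{s_0}w^4 .\]
We may use this $\psi$ in \eqref{integrated} with $s=s_0$. The errors from cutting off at infinity tend to zero by \eqref{subcritical} and H\"older's inequality. Near $y$ we have $\cE\le C\rho^{-4}$, so cutting off at distance $t$ costs $O(t^{(n-2)\eta})$.

We have $\nabla\psi^2=-\eta\psi^2X$ on $U$ and $\nabla\psi^2=\eta\psi^2X$ outside. The terms with $c_1$ in \eqref{integrated} are thus at most $C\eta\int\psi^2u^{s_0}\cE'$. By Proposition \ref{algebra}(2) and Young's inequality,
\begin{equation}\label{flux}
\frac c2\int\psi^2u^{s_0}\cE'\le(\tfrac12+C\eta)\Theta_{\rm in}-(\tfrac12-C\eta)\Theta_{\rm out}.
\end{equation}
Since $u\sim\rho^{2-n}$ and $w\sim(n-2)/\rho$ at $y$, we have $\Theta_{\rm in}\to(n-2)^3|S^{n-1}|$ as $\eta\to0$. Given the next lemma, \eqref{flux} and Fatou's lemma yield $\cE'\equiv0$. So $A\equiv0$, which completes the proof of Theorem \ref{rigidity}.

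\begin{lemm}
$\liminf_{\eta\to0}\Theta_{\rm out}\ge(n-2)^3|S^{n-1}|$.
\end{lemm}

\begin{proof}
Let $\theta=|\nabla\rho|^2\le1$ and $h_0=(n-4)/4$. By minimality, $\Div(\rho^{-3}\nabla\rho)=\rho^{-4}(n-4\theta)$. For compactly supported $f\ge0$ this gives
\[h_0^3\int f^4\rho^{-4}(n-4\theta)\le4\int(h_0f/\rho)^3|\nabla f|\le\int|\nabla f|^4+3h_0^4\int f^4\rho^{-4}.\]
Rearranging,
\[\int|\nabla f|^4\ge h_0^4\int f^4\rho^{-4}\Big(1+\frac{4(1-\theta)}{h_0}\Big)\ge\frac{h_0^4}{n-2}\int f^4\rho^{-4}(n-2\theta).\]
Let $s=s_0+\eta<1$ and $\epsilon=(n-2)\eta$. By \eqref{subcritical}, this inequality extends to $f=\min(u,T)^{s/4}$. On $\{\rho\ge1\}$, \eqref{Gbounds} gives $f^4\ge G^s\ge G\rho^{2-\epsilon}$. Hence
\[\Big(\frac s4\Big)^4\int_{\Sigma\setminus U}w^4u^s\ge\frac{h_0^4}{n-2}\int_{\{\rho\ge1\}}G\rho^{-2-\epsilon}(n-2\theta).\]
On the other hand,
\[-\Delta(1+\rho^2)^{-\epsilon/2}\le\epsilon\rho^{-2-\epsilon}(n-2\theta)1_{\{\rho\ge1\}}+C\epsilon(1+\rho^2)^{-2}.\]
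By \eqref{rep} and \eqref{Gbounds},
\[\eta\int_{\{\rho\ge1\}}G\rho^{-2-\epsilon}(n-2\theta)\ge|S^{n-1}|-C\eta .\]
The lemma follows because $4h_0/s_0=n-2$.
\end{proof}

\section{Topology of minimal hypersurfaces with finite index}

\begin{proof}[Proof of Theorem \ref{topology}]
By Theorem \ref{main} the total curvature is finite. Hence $\Sigma$ is proper and has finitely many ends, each a graph asymptotic to a hyperplane (see \cite{Tysk} and \cite[Appendix]{Li}). Let $k$ be their number, and choose $x$ with $A(x)\ne0$. Theorem \ref{general}, applied to $R^{-1}\Sigma$, gives $\vol B_R(x)\le CR^n\ind(\Sigma)$ for large $R$. Therefore $k\le C\ind(\Sigma)$.

By the area formula for the Gauss map, the average number of critical points of a height function is at most $C\int|\det A|\le C\ind(\Sigma)$. Choose a Morse height function with at most $C\ind(\Sigma)$ critical points, in a direction that is not normal to any end. The part of $\Sigma$ inside a large Euclidean ball is a deformation retract of $\Sigma$. On each of its $k$ boundary spheres, the height function has two critical points, both nondegenerate. Morse theory with boundary gives a complex with at most $C\ind(\Sigma)+2k$ cells.
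\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
We may assume that $\Sigma$ is connected. Embed $M$ isometrically in $\RR^d$ and dilate it until it is $\kappa_0$-flat. Theorem \ref{general} shows that, for all $E\ge E(M)$,
\begin{equation}\label{closedE}
\int_\Sigma|A|^n\le C(n)\ind_E(\Sigma)+C(n)E^{n/2}\vol(\Sigma).
\end{equation}
This gives the first assertion. By the Chern--Lashof formula \cite{ChL}, some linear function on $\RR^d$ restricts to a Morse function on $\Sigma$ with at most $C(M)\int(1+|A|^n)$ critical points. The Morse inequalities give the second assertion.

For one-sided embedded $\Sigma$ we localize as in \cite{Can}. Cover $M$ by $K$ coordinate balls, and take subordinate functions with $\sum\chi_\alpha^2=1$. In each ball $\Sigma$ is two-sided, so the two-sided double cover $\hat\Sigma$ consists there of two copies of $\Sigma$. For $E\ge\sup\sum|\nabla\chi_\alpha|^2$ and $f\in C^\infty(\hat\Sigma)$, we have
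\[\sum_\alpha Q(\chi_\alpha f,\chi_\alpha f)\le Q(f,f)+E\int f^2 .\]
Thus $\ind_E(\hat\Sigma)\le2K\ind(\Sigma)$. Apply \eqref{closedE} to $\hat\Sigma$ and argue as before.
\end{proof}

\appendix
\section{Proof of Proposition \ref{algebra}}

Let $Z=\frac12\nabla|A|^2$. We have $\nabla X=B-X\otimes X$, $\tr B=-\gamma|A|^2$ and $\Ric=-A^2$. By the Codazzi equation, $2A^2-|A|^2g$ is divergence free. These facts and the Simons identity give
\begin{align*}
\Div_sZ&=|\nabla A|^2-|A|^4+s\bangle{Z,X},\\
\Div_s(|A|^2X)&=2\bangle{Z,X}-\gamma|A|^4-(1-s)|A|^2w^2,\\
\Div_s(BX-(\tr B)X)&=|B|^2-\gamma^2|A|^4-|AX|^2-(2-s)\big(B(X,X)+\gamma|A|^2w^2\big),\\
\Div_s(2A^2X-|A|^2X)&=2\bangle{A^2,B}+\gamma|A|^4-(1-s)\big(2|AX|^2-|A|^2w^2\big),\\
\Div_s(w^2X)&=2B(X,X)-(3-s)w^4-\gamma|A|^2w^2 .
\end{align*}
Let $\ell=(n-1)/n$. We use parameters $z>0$, $0\le t<2/n$, $0\le\omega<1/\ell$ and $\lambda,\nu,\beta\in\RR$. Set $c_1=z(1+t)$, $c_2=\omega$ and
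\[Y=z(Z-\lambda|A|^2X)+(BX-(\tr B)X)+\nu(2A^2X-|A|^2X)-\beta w^2X .\]
Write a superscript $\circ$ for the trace-free part, and put
\[k=1+\beta-\tfrac s2,\qquad\Phi=\nu(A^2)^\circ-k(X\otimes X)^\circ,\qquad D=B^\circ+\Phi .\]
Then $\cL=z\cL_1+\cL_2$, where
\begin{align*}
\cL_1={}&|\nabla A|^2-(1+t)|\nabla|A||^2-(2\lambda+ts)\bangle{Z,X}\\
&+(t+\gamma\lambda)|A|^4+\big(\lambda(1-s)-\tfrac14(1+t)s^2\big)|A|^2w^2,\\
\cL_2={}&|D|^2-|\Phi|^2-\omega\big|\nabla w+\tfrac s2wX\big|^2+\big(\tfrac{n-2}n\gamma\nu-\ell\gamma^2\big)|A|^4+\beta(3-s)w^4\\
&-\big(1+2\nu(1-s)\big)|AX|^2+\big(\gamma(\beta+s-2)+\nu(1-s)+\tfrac{2k\gamma}n+\omega\big)|A|^2w^2 .
\end{align*}

Work in a frame of principal directions. Let $x_i|A|^2$ be the eigenvalues of $A^2$, so that $0\le x_i\le\ell$. Write $X=we$ with $e=(e_i)$ a unit vector. Almost everywhere, $\nabla A=0$ on $\{A=0\}$ and $B=0$ on $\{X=0\}$, so the choices of $x_i$ and $e$ on these sets do not matter. We need three estimates.

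First, $\nabla A$ is symmetric and trace free. The projection of $A\otimes v$ onto such tensors has squared norm $\frac13|A|^2|v|^2+\frac{2n}{3(n+2)}|Av|^2$. By duality,
\[|\nabla A|^2\ge\sum_iK(x_i)(\nabla_i|A|)^2,\qquad K(x)=\Big(\frac13+\frac{2nx}{3(n+2)}\Big)^{-1}.\]
Here $K(0)=3$ and $K(\ell)=1+\frac2n$. Completing squares, the first line of $\cL_1$ is at least
\[-(\lambda+ts/2)^2|A|^2w^2\sum_i\frac{e_i^2}{K(x_i)-1-t}.\]

Second, we have $|(A^2)^\circ|^2\le\frac{(n-2)^2}{n(n-1)}|A|^4$. This standard inequality says that the Weyl tensor of $\Sigma$ has nonnegative squared norm. Hence
\[|\Phi|^2\le\tfrac{(n-2)^2}{n(n-1)}\nu^2|A|^4-2\nu k\big(|AX|^2-\tfrac1n|A|^2w^2\big)+\ell k^2w^4 .\]

Third, $\nabla w=Be-w^2e$. So $\nabla w+\frac s2wX=De+V$, where
\[V_i=e_i\big(q_2w^2-q_1(x_i)|A|^2\big),\qquad q_1(x)=\nu x+\frac{\gamma-\nu}n,\qquad q_2=\beta-\frac kn .\]
Since $|De|^2\le\ell|D|^2$, we get $|D|^2-\omega|De+V|^2\ge-\omega'|V|^2$, where $\omega'=\omega/(1-\ell\omega)$.

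Together these give $\cL\ge\sum_ie_i^2\,\mathcal Q(x_i,s)$, where $\mathcal Q=\alpha_1|A|^4+\alpha_2|A|^2w^2+\alpha_3w^4$ and
\begin{align*}
\alpha_1={}&z(t+\gamma\lambda)-\ell\gamma^2+\tfrac{n-2}n\gamma\nu-\tfrac{(n-2)^2}{n(n-1)}\nu^2-\omega'q_1^2,\\
\alpha_2={}&z\Big(\lambda(1-s)-\frac{(1+t)s^2}4-\frac{(\lambda+ts/2)^2}{K(x)-1-t}\Big)+\big(\nu(2\beta+s)-1\big)x\\
&+\gamma(\beta+s-2)+\nu(1-s)+\tfrac2nk(\gamma-\nu)+\omega+2\omega'q_1q_2,\\
\alpha_3={}&\beta(3-s)-\ell k^2-\omega'q_2^2 .
\end{align*}
The terms with $\omega'$ combine to $-\omega'(q_1|A|^2-q_2w^2)^2$, and $1/(K(x)-1-t)$ is convex in $x$. So for fixed parameters, $\mathcal Q$ is concave in $x$ and concave in $s$. It therefore suffices to examine $x\in\{0,\ell\}$ and the endpoints of an interval in $s$.

In the following table, each choice of parameters is used on the interval between its two values of $s$. Recall that $\gamma=0$ for $n=5$ and $\gamma=2/5$ for $n=6$. The last three columns give $10^4\alpha_i$, rounded down. The two zeros in the column of $\alpha_3$ are exact.

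{\small
\[
\begin{array}{c|cccccc|c|r|c|c}
n&z&t&\lambda&\nu&\beta&\omega&s&\alpha_3&(\alpha_1,\alpha_2)_{x=0}&(\alpha_1,\alpha_2)_{x=\ell}\\\hline
5&3&.2&.2&1&5/6&0&1/3&0&(1500,2092)&(1500,2833)\\
&&&&&&&.5&777&(1500,-1625)&(1500,-625)\\\hline
5&.6&.3&0&.4&.8&.2&.5&208&(1064,825)&(942,-25)\\
&&&&&&&1&1785&(1064,-2316)&(942,-2443)\\\hline
6&6.7&0&.27&1.2&.75&0&.5&0&(1422,1415)&(1422,871)\\
&&&&&&&.56&292&(1422,-1136)&(1422,-1080)\\\hline
6&2.3&0&.31&.75&.78&.09&.56&8&(515,-22)&(206,14)\\
&&&&&&&.59&145&(515,-522)&(206,-296)\\\hline
6&1.25&.06&.26&.6&.78&.12&.59&43&(395,-215)&(106,-118)\\
&&&&&&&.62&174&(395,-486)&(106,-256)\\\hline
6&.8&.18&.12&.5&.78&.15&.62&65&(490,-199)&(216,-162)\\
&&&&&&&.8&771&(490,-1152)&(216,-628)\\\hline
6&.8&.3&-.17&.4&.6&.4&.8&240&(736,452)&(69,-203)\\
&&&&&&&1.4&1635&(736,-2160)&(69,-403)
\end{array}
\]}

In every line with $s>s_0$ we have $\alpha_1,\alpha_3>0$, and either $\alpha_2>0$ or $\alpha_2^2<4\alpha_1\alpha_3$. In the two lines with $s=s_0$ we have $\alpha_1,\alpha_2>0$ and $\alpha_3=0$. By concavity, $\cL\ge c(|A|^4+w^4)$ locally uniformly for $s\in(s_0,s_2]$. Since $t<2/n$ and $\omega<1/\ell$, we also have
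\[\cL\ge c(|\nabla A|^2+|D|^2)-C(|A|^4+w^4).\]
A convex combination of these two inequalities proves (1).

At $s=s_0$ we have $\omega=0$ and $\beta(3-s)=\ell k^2$. Thus
\[\cL\ge c(|A|^4+|A|^2w^2),\qquad\cL\ge c(|\nabla A|^2+|D|^2)-C(|A|^4+|A|^2w^2).\]
Hence $\cL\ge c\,\cE'$ for $\cE'=|A|^4+|A|^2w^2+|\nabla A|^2+|D|^2$. Finally,
\[Y=DX+(\ell k-\beta)w^2X+O\big(|A|^2w+|A||\nabla A|\big),\]
and $\ell k-\beta=\frac12$ in both dimensions. This proves (2). \qed

\end{document}
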